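\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Frac}{\mathrm{Frac}}
\numberwithin{equation}{section}

\begin{document}
\title{The N\'eron component series in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

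\begin{abstract}
Let $K$ be a complete discretely valued field with uniformizer $\pi$ and separably closed residue field of characteristic $p>0$. Halle and Nicaise proved that the numbers of N\'eron components of a tamely ramified abelian $K$-variety over the tame extensions of $K$ have a rational generating series. We remove both tameness conditions. For every abelian $K$-variety, the series taken over the extensions $s^d+s^{d+1}=\pi$ of \emph{all} degrees $d$ is rational, and the order of its pole at $T=1$ exceeds the tame potential toric rank by one. The residue field may be imperfect. This follows from a comparison theorem for extensions whose different exceeds the tame value by a small fraction of the degree. For the extensions $s^d=\pi$, rationality fails in every residue characteristic.
\end{abstract}
\maketitle

\section{Introduction}
Let $R$ be a complete discrete valuation ring with quotient field $K$, uniformizer $\pi$ and separably closed residue field $k$ of characteristic $p>0$. For an abelian $K$-variety $A$, we write $\phi(A)$ for the number of components of the special fiber of its N\'eron model, and $t(A)$ for the toric rank of this fiber. If $p\nmid d$, then $K$ has a unique extension $K(d)$ of degree $d$. We put $t_{tame}(A)=\max_d t(A_{K(d)})$. Halle and Nicaise \cite{HN} introduced the N\'eron component series
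$$S_\phi(A;T)=\sum_{p\nmid d}\phi(A_{K(d)})T^d.$$
Their main theorem \cite[6.5]{HN} states that it is rational, with a pole of order $t_{tame}(A)+1$ at $T=1$, provided that $A$ is tamely ramified or has potential purely multiplicative reduction. They expected the same for every $A$. For algebraically closed $k$, they proved it for elliptic curves \cite[6.8]{HN}, and later for Jacobians of curves of index one \cite{HNbook}. Also for algebraically closed $k$, Overkamp and Vanni \cite{OV} recently proved the rationality of the related motivic zeta function for unirational groups and for abelian varieties with potential purely multiplicative reduction. All these results concern degrees prime to $p$.

In this paper, we allow every $A$, every $k$ and every degree. When $p$ divides $d$, an extension of degree $d$ has to be chosen. Fix a unit $u\in k[[s]]$ with $du/ds\neq0$, for instance $u=1+s$. For each $d\geq1$, let $K_d$ be any totally ramified extension of degree $d$ with a uniformizer $s$ such that $\pi/s^d\equiv u(s)$ modulo $\pi$. We prove in Theorem \ref{thm-rat} that
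$$\sum_{d\geq1}\phi(A_{K_d})T^d$$
\emph{is rational, with a pole of order $t_{tame}(A)+1$ at $T=1$}. If $k$ is algebraically closed, one can instead take for $K_d$ any extension of degree $d$ with the smallest possible different. The series is then canonical up to a polynomial.

The terms of degree prime to $p$ form $S_\phi(A;T)$, and we obtain the statement expected in \cite{HN} over every separably closed residue field (Corollary \ref{cor-tame}). The condition on $u$ cannot be omitted: for $u=1$ and every $p$, there is a Jacobian whose series is irrational (Proposition \ref{prop-example}). An oscillation of the kind responsible for this was observed by T. and V. Dokchitser for an elliptic curve in the cyclotomic $\Z_3$-tower \cite[5.4]{DD}.

The main step is Theorem \ref{thm-main}. Let $K'/K$ be totally ramified of degree $d$, with uniformizer $s$ and different exponent $d-1+\delta$. We show that there are constants $N$ and $C$, depending only on $A$, such that for $d\geq C(\delta+1)$ the number
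$$\phi(A_{K'})/d^{\,t(A_{K'})}$$
depends only on $d$ modulo $N$ and on $\pi/s^d$ modulo $s^{C(\delta+1)}$. The linear dependence on $\delta$ is optimal. The proof does not give explicit constants.

As in the work of Edixhoven \cite{Ed} and Chai \cite{Chai}, we reach N\'eron models through Weil restriction and smoothening. Chai's congruence results require a precision that is large compared with the ramification of a splitting field. Here that ramification grows with $d$, while the precision stays fixed. We control the smoothening by a flow of polydiscs. It uses an elimination for additive polynomials in the spirit of Tits' theory of wound groups and of van den Dries and Kuhlmann \cite{DK}, and it terminates because of a lexicographic invariant similar to those of weighted resolution \cite{ATW}. Two extensions are then compared by an ultraproduct argument of Ax--Kochen type.

The paper is organized as follows. Section \ref{sec-prelim} contains preliminaries, including a reduction to toric rank zero. Section \ref{sec-poly} constructs the flow. In Section \ref{sec-ext} we deduce that, over a suitable transcendental extension of $K$, the N\'eron model has the extension property for a large class of valuation rings. The comparison theorem is proved in Section \ref{sec-main}, and the series are treated in Section \ref{sec-rat}.

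\section{Preliminaries}\label{sec-prelim}
\subsection{Notation}
Real valuations on extensions of $K$ are denoted by $v$ and normalized by $v(\pi)=1$. An extension of discrete valuation rings has \emph{index one} if it preserves uniformizers and its residue extension is separable.

Let $H$ be a smooth commutative group of finite type over a discretely valued field, with semi-abelian identity component. We use two standard facts.
\begin{itemize}
\item[(N1)] $H$ has a N\'eron $lft$-model, whose formation commutes with extensions of index one \cite[10.2.2, 10.1.3]{BLR}.
\item[(N2)] If the field is complete, every morphism from the generic fiber of a smooth formal scheme to $H^{an}$ extends to the formal completion of this model \cite[6.2]{BS}.
\end{itemize}
We write $\Phi(H)$ for the component group and $\phi(H)$ for its order. A torsor $V$ under a semi-abelian variety has finite order, so it is a connected component of such a group $H$. We call its closure in the N\'eron $lft$-model of $H$ the N\'eron model of $V$. It inherits (N1) and (N2).

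\subsection{Totally ramified extensions}
Let $K'/K$ be totally ramified of degree $d$, with valuation ring $R'$. A uniformizer $s$ identifies $R'/\pi$ with $k[s]/s^d$. We say that $K'$ has \emph{type} $u\in k[[s]]^\times$ if $\pi/s^d$ reduces to $u$ for some choice of $s$. Every type occurs in every degree: take $R'=R[[s]]/(s^d\hat u-\pi)$ for a lift $\hat u$ of $u$. The tame extension $K(d)$ has every type.

We write the exponent of the different as $d-1+\delta(K')$. Then $\delta(K')\geq0$, with equality iff $p\nmid d$. If $K'$ has type $u$, then
\begin{equation}\label{eq-delta}
\delta(K')=\mathrm{ord}_s\Bigl(d+\frac{s}{u}\frac{du}{ds}\Bigr)
\end{equation}
whenever one of the two sides is less than $d$.

\begin{definition}
Two totally ramified extensions of $K$ are $(N,r)$-congruent if their degrees are at least $r$ and congruent modulo $N$, and they have types $u'$ and $u''$ with $u'\equiv\mu^Nu''\bmod s^r$ for some $\mu\in k^\times$.
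\end{definition}

\begin{lemma}\label{lem-disjoint}
Let $L/K$ be finite Galois, and let $e'$ be the prime-to-$p$ part of its degree. If $d>[L:K]\delta(K')$, then $K'\cap L=K(\gcd(d,e'))$.
\end{lemma}
\begin{proof}
Put $K_1=K'\cap L$. Transitivity of the different gives $\delta(K_1)/[K_1:K]\leq\delta(K')/d$. Hence $\delta(K_1)=0$, and $K_1$ is the largest common tame subextension.
\end{proof}

\subsection{Rigid uniformization}\label{subsec-unif}
Let $L/K$ be the minimal extension over which $A$ has semi-abelian reduction, and let $G$ be its Galois group. By \cite[\S1]{BX}, we have $A^{an}=\widetilde E^{an}/M$. Here $M$ is a lattice that splits over $L$, and $\widetilde E$ is an extension of an abelian variety with good reduction over $L$ by a torus $\TT$ that splits over $L$. The maximal split subtorus $\TT_{sp}$ has dimension $\mathrm{rank}\,M^G=t(A)$ \cite[3.13]{HN}. We put $E=\widetilde E/\TT_{sp}$. Each $\eta\in H^1(G,M)$ gives a class in $H^1(G,E(L))$, and so an $E$-torsor $V_\eta$. The following d\'evissage is a variant of the one in \cite[\S5]{HN}.

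\begin{lemma}\label{lem-unif}
There is a rational number $\iota>0$ such that, for every totally ramified extension $K'$ of degree $d$ that is linearly disjoint from $L$, we have $t(A_{K'})=t(A)$ and
$$\phi(A_{K'})=\iota\, d^{\,t(A)}\,\phi(E_{K'})\cdot\#\{\eta\in H^1(G,M)\mid V_\eta(K')\neq\emptyset\}.$$
\end{lemma}
\begin{proof}
The toric rank over $K'$ is still $\mathrm{rank}\,M^G$. The formal N\'eron models of $\widetilde E_{K'}$ and $A_{K'}$ have the same identity component \cite[2.3]{BX}. Galois cohomology therefore yields an exact sequence
$$0\to M^G\to\Phi(\widetilde E_{K'})\to\Phi(A_{K'})\to H^1(G,M)\to H^1(K',\widetilde E).$$
The last group embeds in $H^1(K',E)$, by Hilbert 90. By \cite[4.11]{BX}, the group $\Phi(\widetilde E_{K'})$ is an extension of the finite group $\Phi(E_{K'})$ by $\Phi((\TT_{sp})_{K'})$. The valuation $v$ identifies $\Phi(\widetilde E_{K'})\otimes\Q$ with $X_*(\TT_{sp})\otimes\Q$. In this space, $\Phi((\TT_{sp})_{K'})$ is $d^{-1}X_*(\TT_{sp})$, and $M^G$ is a lattice independent of $K'$. The formula follows by comparing covolumes.
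\end{proof}

\subsection{Additive forms}
For a real valued field $F$, let $\gr F=\bigoplus_\gamma F^{\geq\gamma}/F^{>\gamma}$. We write $\ini(x)\in\gr F$ for the initial form of $x\in F$, and $F^{\gr}$ for the quotient field of $\gr F$. Thus $K^{\gr}=k(\tilde\pi)$, where $\tilde\pi=\ini(\pi)$ is transcendental. We call $F'/F$ \emph{log separable} if $F'^{\gr}/F^{\gr}$ is separable. Tame extensions are log separable.

Let $\kappa$ be a field of characteristic $p$. Consider a form $Q(X)=\sum_ic_iX_i^{q_i}$, where the $c_i$ are vectors over $\kappa$ and the $q_i$ are powers of $p$. We call $Q$ \emph{anisotropic} if it has no non-trivial zero over $\kappa$.

\begin{lemma}\label{lem-forms}
Let $Q$ be anisotropic and let $\kappa'/\kappa$ be separable. Then $Q$ is anisotropic over $\kappa'$. If $a$ has coordinates in $\kappa'$ and $Q(a)$ has coordinates in $\kappa$, then $a$ has coordinates in $\kappa$.
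\end{lemma}
\begin{proof}
We may assume that $\kappa'/\kappa$ is finitely generated. For the first assertion we may assume that it is finite, by specializing a smooth subalgebra. Let $(\beta_l)$ be a basis, and put $q=\max q_i$. Raising it to a power of $p$ gives another basis, so we can write $a_i=\sum_la_{il}\beta_l^{q/q_i}$ with $a_{il}\in\kappa$. Then $Q(a)=\sum_l\beta_l^qQ((a_{il})_i)$, which vanishes only for $a=0$.

For the second assertion, $a\otimes1-1\otimes a$ is a zero of $Q$ over $\kappa'\otimes_\kappa\kappa'$. This ring embeds in a product of separable extensions of $\kappa$, so $a\otimes1=1\otimes a$.
\end{proof}

\section{Polydisc groups}\label{sec-poly}
\subsection{Frames}
For $w\in\Q^n$, let $D(w)$ be the open polydisc $v(x_i)>w_i$ over $K$. A \emph{morphism} $D(w)\to D(w')$ is a tuple of series $\sum_\alpha c_{j\alpha}x^\alpha\in K[[x]]$ without constant term, in which every term has non-negative \emph{excess}
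$$v(c_{j\alpha})+\alpha\cdot w-w'_j.$$
These inequalities can be tested on points over tame extensions, because such points compute Gauss norms for a dense set of radii. The \emph{reduction} of a morphism is the tuple of series over $K^{\gr}$ obtained by dropping the terms of positive excess and replacing the other coefficients by their initial forms. Reduction commutes with composition. After rescaling over a finite extension, morphisms become integral power series. Hence an endomorphism of $D(w)$ whose linear part has determinant one is invertible.

A \emph{polydisc group} is a polydisc $P=D(w)$ with a commutative formal group law that is a morphism. A curve $\gamma(\lambda)$ in $P$ is \emph{$p$-typical} if $\sum_{\zeta^\ell=1}\gamma(\zeta\lambda)=0$ in $P$ for all primes $\ell\neq p$. This property is preserved by sums, homomorphisms, reduction and the substitutions $\lambda\mapsto a\lambda^{p^m}$. The order of a non-zero $p$-typical curve is a power of $p$: if $\ell$ divided it, the above sum would have a non-zero leading term.

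A \emph{frame} of $P$ is a family of $p$-typical morphisms $\gamma_i:D(w_i)\to P$ such that $x\mapsto\sum_i\gamma_i(x_i)$ is an automorphism of $D(w)$. We then use the $x_i$ as coordinates. A frame is obtained by applying Cartier's $p$-typical projector \cite{Laz} to the coordinate axes. Indeed, this projector is defined over every $\Z_{(p)}$-algebra, commutes with base change and rescaling, and preserves tangent vectors.

For the rest of this section, we fix a homomorphism of polydisc groups $f:X\to Y=D(b)$. For a point $y$ of $Y$, put $\nu(y)=\min_j(v(y_j)-b_j)$. The \emph{leading form} of $y$ is the vector of the classes of the $y_j$ in degree $b_j+\nu(y)$. For rational $\rho\geq0$, the locus $Y_\rho=\{\nu>\rho\}$ is a polydisc group. If $\rho>0$, its group law reduces to addition.

\begin{definition}
A stage consists of a rational number $\rho\geq0$, a polydisc group $P=D(w)$ with a frame $(\gamma_i)$, and a homomorphism $P\to X$ such that $f$ induces a morphism $P\to Y_\rho$. Let $q_i$ be the order of the reduction of $f\gamma_i:D(w_i)\to Y_\rho$. We call $i$ passive if $q_i=\infty$. Otherwise we call $i$ active, and write $c_i\lambda^{q_i}$ for the lowest term of this reduction. The stage is prepared if the form $Q=\sum_{i\ \mathrm{active}}c_iX_i^{q_i}$ is anisotropic over $K^{\gr}$.
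\end{definition}

\begin{lemma}\label{lem-prepare}
Every stage can be prepared by changing its frame.
\end{lemma}
\begin{proof}
Start with $I=\emptyset$. As long as some index outside $I$ has finite order, pick $i\notin I$ with $q_i$ minimal. If the form indexed by $I\cup\{i\}$ is anisotropic, \emph{accept} $i$ into $I$. Otherwise, \emph{correct} $\gamma_i$ as follows. Throughout the process we will have $q_l\leq q_i$ for $l\in I$.

After scaling a non-trivial zero, we have a relation $c_i+\sum_{l\in I}c_la_l^{q_l}=0$ with $a_l\in k(\tilde\pi)$. The $j$-th coordinate of $c_l$ is homogeneous of degree $b_j+\rho-q_lw_l$. So the relation persists if we replace $a_l$ by the term of degree $w_l-w_iq_i/q_l$ in its Laurent expansion. Write this term as $\ini(\alpha_l)$, with $\alpha_l\in K$ possibly zero, and replace $\gamma_i$ by
$$\gamma_i(\lambda)+\sum_{l\in I}\gamma_l(\alpha_l\lambda^{q_i/q_l}).$$
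We still have a frame, since the linear part changes by a unipotent matrix. The order $q_i$ has increased.

If the process is infinite, then $I$ stabilizes, and the orders of the other indices tend to infinity. So do the exponents $q_i/q_l$ in the corrections. The curves thus converge $\lambda$-adically to a frame in which all indices outside $I$ are passive.
\end{proof}

\subsection{The flow}
Consider a prepared stage, and put $1/\infty=0$. Let $\rho'$ be the minimum of $\lfloor\rho\rfloor+1$ and of the numbers $\rho+\varepsilon/(1-a/q_i)$, where $\varepsilon$ is the excess of a term of degree $a<q_i$ in a coordinate of some $f\gamma_i$. These excesses are positive and have bounded denominators. Hence the minimum exists and $\rho'>\rho$. We put
$$w'_i=w_i+(\rho'-\rho)/q_i,\qquad \theta(x)=\rho+\min_{i\ \mathrm{active}}q_i(v(x_i)-w_i).$$

\begin{lemma}\label{lem-flow}
\begin{enumerate}
\item Let $F$ be complete and log separable over $K$, and let $x\in P(F)$. If $\theta(x)\geq\rho'$, then $\nu(f(x))\geq\rho'$. If $\theta(x)<\rho'$, then $\nu(f(x))=\theta(x)$. In this case $f(x)$ has leading form $Q(\xi)$, where $\xi_i=\ini(x_i)$ if $i$ attains the minimum in $\theta(x)$, and $\xi_i=0$ otherwise.
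\item The polydisc $P'=D(w')$ is a subgroup of $P$. With $\rho'$ and the same curves, it forms a stage, called the successor. If $i$ was active, the new reduction of $f\gamma_i$ is a polynomial with highest term $c_i\lambda^{q_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\eta=\min(\theta(x),\rho')-\rho>0$. A term of degree $a$ and excess $\varepsilon$ in $f\gamma_i(x_i)$ has $\nu$-value
$$\rho+\varepsilon+a(v(x_i)-w_i)\geq\rho+\varepsilon+a\eta/q_i.$$
For $a<q_i$ we have $\varepsilon\geq(\rho'-\rho)(1-a/q_i)$. So all these values are at least $\rho+\eta$. If $\theta(x)<\rho'$, equality holds exactly for the terms that make up $Q(\xi)$, and $Q(\xi)\neq0$ by Lemma \ref{lem-forms}. Finally, $f(x)$ is the sum in $Y$ of the points $f\gamma_i(x_i)$. It differs from their ordinary sum by terms of $\nu$-value at least $2(\rho+\eta)$.

(2) Let $\rho\leq\rho''<\rho'$. By (1), the polydisc $\{\theta>\rho''\}$ has the same tame points as the preimage of $Y_{\rho''}$ in $P$. So the group law is a morphism on it. The inequalities on the coefficients pass to the limit $\rho''\to\rho'$, so $P'$ is a polydisc group. The excess of a term of degree $a$ in $f\gamma_i$ changes by $(\rho'-\rho)(a/q_i-1)$, which gives the other assertions.
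\end{proof}

\begin{prop}\label{prop-flow}
There is a sequence of prepared stages $(\rho_h,P_h)_{h\geq0}$ with $\rho_0=0$, $P_0=X$ and $\rho_h\to\infty$, in which each stage is obtained by preparing the successor of the previous one.
\end{prop}
\begin{proof}
We prepare each successor by the process of Lemma \ref{lem-prepare}. Keep the notation $q_i,c_i$ for the previous stage. Among the indices of minimal current order, we give priority to those whose current order equals $q_i$. Call the acceptance of $i$ \emph{early} if its current order is less than $q_i$.

Before the first early acceptance, the following holds by induction, using Lemma \ref{lem-flow}(2). For each accepted $l$, the reduction of $f\gamma_l$ is the monomial $c_l\lambda^{q_l}$. Since $Y_{\rho'}$ has additive reduction, a correction of $\gamma_i$ removes the lowest term of the reduction of $f\gamma_i$ and changes no other term. It never removes $c_i\lambda^{q_i}$, because the previous form $Q$ is anisotropic. In particular, the current order of each $i$ is at most $q_i$.

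If there is no early acceptance, it follows that the new orders are again the $q_i$. Otherwise, let $q$ be the order at the first early acceptance. By the priority rule, all indices with $q_l\leq q$ have already been accepted, with order $q_l$. Hence the increasing rearrangement of the orders has become lexicographically smaller. This can happen only finitely often.

So from some stage on, the $q_i$ are constant, and then so are the numbers $\omega_i=w_i-\rho/q_i$. Every later $\rho_h$ is an integer or satisfies
$$(1-a/q_i)\rho_h\in\Z+a\omega_i-b_j$$
for some $i,j$ and some integer $0<a<q_i$. The $\rho_h$ therefore have bounded denominators. As they increase strictly, they tend to infinity.
\end{proof}

\section{Extending points to the N\'eron model}\label{sec-ext}
Let $L/K$ be finite Galois, with group $G$ and valuation ring $R_L$. Let $E$ be a semi-abelian $K$-variety. We assume that $E_L$ has a model $\cE$ over $R_L$ that is an extension of an abelian scheme by a split torus, whose cocharacter lattice $\Lambda$ satisfies $\Lambda^G=0$. This holds for the group $E$ of Section \ref{subsec-unif}.

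Let $W$ be the Weil restriction of $E_L$ to $K$, and consider
$$f:W\to\prod_{\sigma\in G}W,\qquad x\mapsto(\sigma x-x)_\sigma.$$
Its kernel is $E$. We fix a cocycle $c\in Z^1(G,E(L))$, and let $V=f^{-1}(c)$ be the associated $E$-torsor.

Choose formal coordinates $y_l$ along the zero section of $\cE$, and an orthogonal basis $(\beta_a)$ of $L/K$. Writing $y_l=\sum_ax_{la}\beta_a$ defines a polydisc $X=\{v(x_{la})>-v(\beta_a)\}$ in $W^{an}$. The group law and the semilinear action of $G$ are given by series over $R_L$ in the $y_l$. By orthogonality, they become morphisms in the sense of Section \ref{sec-poly}. So $f$ induces a homomorphism of polydisc groups $X\to Y=\prod_\sigma X$, to which we apply Proposition \ref{prop-flow}.

The map $W\to f(W)$ is smooth. We can thus choose $h_0>0$ such that it has an analytic section $\psi$ over $f(W)\cap\{\nu\geq\rho_{h_0}\}$, with $\psi(0)=0$. Let $e$ be a common multiple of $p|G|^2$ and of the denominators of $\rho_h$ and of the numbers $w_i$ defining $P_h$, for $h\leq h_0$. It does not depend on $c$. We put
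$$\cO=\bigl(R[\tau,z]/(\tau^ez-\pi)\bigr)_{(\tau)}.$$
This is the ring of the Gauss valuation on $\cK=K(\tau)$ with $v(\tau)=1/e$. It has uniformizer $\tau$ and residue field $k(z)$. Let $\cV$ be the N\'eron model of $V_\cK$ over $\cO$.

Let $O$ be a valuation ring of any rank that dominates $\cO$. Put $\fp=\bigcap_n\pi^nO$ and $\fm=\sqrt{\pi O}$. The field $F=\Frac(O/\fp)$ carries a real valuation with ring $(O/\fp)_\fm$. We call it the \emph{real valued field of $O$}.

\begin{prop}\label{prop-ext}
Assume that $O$ is henselian, and that
\begin{enumerate}
\item its residue field is separable over $k(z)$,
\item its real valued field $F$ is log separable over $K$,
\item $L\otimes_K\Frac(O)$ is a field.
\end{enumerate}
Then $V(\Frac(O))=\cV(O)$.
\end{prop}
\begin{proof}
Let $x\in V(\Frac(O))$. It suffices to extend $x$ over some valuation ring dominating $O$.

\medskip
\textit{Step 1: we may assume that $F$ is log separable over $\cK$.}
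Replace $O$ by the henselization of its Gauss extension $O(y)$, where $y$ is a unit with transcendental residue, and replace $(\tau,z)$ by $(\tau y,zy^{-e})$. The Gauss extension $\cO(y)$ has index one over both the old and the new copy of $\cO$. By (N1), the pull-back of $\cV$ is unchanged. Conditions (1) and (2) persist. So does (3), because the Gauss valuation extends uniquely to $L\otimes_K\Frac(O)(y)$. The new field $F^{\gr}$ is separable algebraic over the old one with the transcendental element $\ini(\tau y)$ adjoined. Hence it is separable over the new $\cK^{\gr}=K^{\gr}(\ini(\tau y))$.

\medskip
\textit{Step 2: a first model.}
Let $\cO_L$ be the valuation ring of $L(\tau)$. It is free over $\cO$, with basis $\beta_a\tau^{-ev(\beta_a)}$, and $\cO_L/\tau$ is a field. The ring $\cO_L\otimes_\cO O$ is local by (3) and has reduced closed fiber by (1). So it is a valuation ring, with the same value group $\Gamma$ as $O$.

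Let $\cG_0$ be the Weil restriction of $\cE_{\cO_L}$ to $\cO$. Then $\cG_0(O)$ is the kernel of the $G$-equivariant valuation map $\val:W(\Frac(O))\to\Lambda\otimes\Gamma$. Since $\Lambda^G=0$, the equation $f(x)=c$ gives
$$-|G|\,\val(x)=\sum_\sigma\val(c_\sigma).$$
As $|G|^2$ divides $e$, there is a cocharacter $\chi\in\Lambda$ such that $x_0=\chi(\tau)\in W(\cK)$ satisfies $x-x_0\in\cG_0(O)$.

In particular, $x$ is defined over $O[1/\pi]=O_\fp$, so we may replace $O$ by $O/\fp$. We then replace $O$ and $\cO$ by the $\pi$-adic completions of their strict henselizations. Now $F=\Frac(O)$ is complete and $\fm$ is the maximal ideal of its real valuation ring. The residue field $\kappa$ of $\cO$ is separably closed. The extension $F/\cK$ is still log separable, and the residue fields of $O$ and of $F$ are separable over $\kappa$. We will not use (3) again. We rescale all polydisc coordinates by powers of $\tau$ whenever we reduce them.

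\medskip
\textit{Step 3: smoothening.}
Put $\cY_0=\prod_\sigma\cG_0$. For $h\leq h_0$, let $\cY_h$ be its $e\rho_h$-fold dilatation at the origin, and let $\cG_h$ be the group smoothening of $\cG_0\times_{\cY_0}\cY_h$ \cite[7.1.5]{BLR}. This is a smooth model of $W_\cK$ of finite type, and
\begin{equation}\label{eq-univ}
\cG_h(\Omega)=\{g\in\cG_0(\Omega)\mid f(g)\equiv0\bmod\tau^{e\rho_h}\}
\end{equation}
for smooth $\cO$-algebras $\Omega$. The same holds if $\Omega$ is an adic completion of a polynomial ring over $\cO$, since $\Omega$ is then a filtered colimit of smooth algebras \cite{Pop}.

Let $\overline P_{h+1}\subset P_h$ be the locus $\theta\geq\rho_{h+1}$. It is obtained from $P_{h+1}$ by closing the discs in the directions that are active for $P_h$. Its ring is $\cO\langle x_{\mathrm{active}}\rangle[[x_{\mathrm{passive}}]]$, so it maps to $\cG_{h+1}$ by \eqref{eq-univ}.

\medskip
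\textit{Claim 1: the completion of $\cG_h$ at the origin of its special fiber is $P_h$.}
This holds for $h=0$. Assume it for $h$. We have just seen that $P_{h+1}$ maps to the completion of $\cG_{h+1}$. Conversely, this completion maps to $P_h$ by series without constant term. By Lemma \ref{lem-flow}(1), its points over tame extensions of $\cK$ land in $\overline P_{h+1}$. So these series define a morphism to $P_{h+1}$, inverse to the first map.

\medskip
Let $Z$ be the identity component of the Zariski closure of the $\kappa$-points in the kernel of $\cG_{h,\kappa}\to\cY_{h,\kappa}$. It is a smooth group, and $\cG^o_{h+1,\kappa}$ maps to it.

\medskip
\textit{Claim 2: $\cG^o_{h+1,\kappa}\to Z$ is smooth and surjective.}
Every vector in $\mathrm{Lie}(Z)$ is tangent to an arc in $Z(\kappa[[\lambda]])$ through the origin. The active coordinates of this arc vanish, since otherwise the lowest terms of its image under $f$ would give a non-trivial zero of $Q$. So $\mathrm{Lie}(Z)$ lies in the span of the passive directions. These come from $\mathrm{Lie}(\cG_{h+1,\kappa})$, because $w'_i=w_i$ for passive $i$. Hence the map is surjective on Lie algebras, which proves the claim.

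\medskip
\textit{Step 4: for each $h\leq h_0$, there is $x_h\in W(\cK)$ with $x-x_h\in\cG_h(O)$.}
Assume this for some $h<h_0$. Consider the Zariski closure in $\cG_{h,\kappa}$ of the reduction of $x-x_h$ modulo $\fm$. It is integral and geometrically reduced, so its $\kappa$-points are dense. The map to $\cY_{h,\kappa}$ is constant on it, since $f(x-x_h)=c-f(x_h)$ is $\cK$-rational. After adding to $x_h$ a lift of one of these $\kappa$-points, we may assume that $x-x_h$ reduces to a point of $Z(O/\fm)$. Since $O$ is strictly henselian, Claim 2 lets us lift that point to $g\in\cG_{h+1}(O)$. By Claim 1,
$$x=x_h+g+y\qquad\text{with }y\in P_h(F).$$

Suppose that $\nu(c-f(x_h))<\rho_{h+1}$. Then $f(y)$ and $c-f(x_h)$ have the same $\nu$-value and the same leading form. By Lemma \ref{lem-flow}(1), this form is $Q(\xi)$, with each $\xi_i$ equal to $\ini(y_i)$ or $0$. By Lemma \ref{lem-forms} and Step 1, the $\xi_i$ lie in $\cK^{\gr}$. Being homogeneous, they are the initial forms of the coordinates of a point $y_0\in P_h(\cK)$. Replacing $(x_h,y)$ by $(x_h+y_0,y-y_0)$ increases $\nu(c-f(x_h))$ by at least $1/e$.

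After finitely many such replacements, we have $f(y)\in\cY_{h+1}(O)$, and therefore $y\in\overline P_{h+1}(F)$. Let $\bar y_i\in\Frac(O/\fm)$ be the residues of its active coordinates, rescaled for $\overline P_{h+1}$. By Lemma \ref{lem-flow}(2), the vector
$$\sum_{i\ \mathrm{active}}\bigl(c_i\bar y_i^{q_i}+\text{terms of lower degree in }\bar y_i\bigr)$$
has coordinates in the valuation ring $O/\fm$. After rescaling, all the coefficients are vectors over $\kappa$.

Suppose that some $\bar y_i$ is not in $O/\fm$. Among the indices for which $\bar y_i^{q_i}$ has minimal valuation, choose $l$ with $q_l$ maximal. Dividing by $\bar y_l^{q_l}$ and reducing, we find a non-trivial zero of $Q$ over the residue field of $O$. This contradicts Lemma \ref{lem-forms}. So $y$ is an $O$-point of $\overline P_{h+1}$, hence of $\cG_{h+1}$, and we can take $x_{h+1}=x_h$.

\medskip
\textit{Step 5: conclusion.}
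The formula $g\mapsto x_{h_0}+g-\psi(f(x_{h_0}+g)-c)$ defines a morphism from the generic fiber of the smooth formal scheme $\widehat{\cG}_{h_0}$ to $V_\cK^{an}$. By (N2), it extends to $\widehat{\cG}_{h_0}\to\widehat{\cV}$. It sends $x-x_{h_0}$ to $x$, so $x\in\cV(O)$.
\end{proof}

\section{The component group under wild ramification}\label{sec-main}
\begin{prop}\label{prop-compare}
Let $E$, $V$ and $e$ be as in Section \ref{sec-ext}. There is a constant $C$ with the following property. If $K'$ and $K''$ are linearly disjoint from $L$ and $(e,r)$-congruent for some $r\geq C(\delta(K')+1)$, then $\Phi(E_{K'})\cong\Phi(E_{K''})$, and $V(K')$ is non-empty iff $V(K'')$ is.
\end{prop}
\begin{proof}
Otherwise there is a sequence of counterexamples $K'_n,K''_n$ with $r_n/(\delta_n+1)\to\infty$, where $\delta_n=\delta(K'_n)$. By \eqref{eq-delta}, we may assume that $\delta(K''_n)=\delta_n$. We replace $r_n$ by $\lfloor r_n/e\rfloor$. Fix a non-principal ultrafilter. We denote ultraproducts by a star, and omit the index $n$ for their elements. Put
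$$O'={}^*R'[1/s^{\delta+1}],\qquad O''={}^*R''[1/s^{\delta+1}].$$
These are henselian valuation rings in which $s^r$ is not a unit. The identifications $R'_n/s^{r_n}=k[s]/s^{r_n}=R''_n/s^{r_n}$ give a common quotient
$$\overline O=O'/s^r=O''/s^r.$$
Let $a\in\{0,\ldots,e-1\}$ be the common residue of the degrees $d'$ and $d''$. We send $\tau$ to $s^{(d'-a)/e}$ in $O'$, and to $\hat\mu^{-1}s^{(d''-a)/e}$ in $O''$, where $\hat\mu_n\in R^\times$ lifts the constant in the congruence $u'_n\equiv\mu_n^eu''_n$. In both cases, $\tau$ maps to $0$ in $\overline O$, and $z=\pi/\tau^e$ maps to the unit $s^au'$.

In the next two claims, $R_n$ is any complete extension of index one of $R'_n$, with residue field $k_n$ and quotient field $K_n$, and $O={}^*R[1/s^{\delta+1}]$ is formed from the $R_n$. The claims apply equally to extensions of $R''_n$.

\medskip
\textit{Claim 1: $O$ dominates $\cO$ and satisfies the conditions of Proposition \ref{prop-ext}.}
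Since $k_n/k$ is separable, we have $R_n/\pi\cong k_n[s]/s^{d'_n}$ as $k[s]$-algebras. Therefore the residue field $\kappa_O$ of $O$, and the graded ring of its real valued field $F$, do not change if we replace $R_n$ by $k_n[[s]]$ and $\pi$ by $s^{d'_n}u'_n$.

For a finite purely inseparable extension $k'/k$, tensoring $\kappa_O$ or $\gr F$ with $k'$ amounts to replacing $k_n$ by the field $k_n\otimes_kk'$, so it gives a domain. Thus $\kappa_O$ and $F^{\gr}$ are separable over $k$. The $k$-derivation $s\,d/ds$ does not decrease orders, so it acts on both fields. By \eqref{eq-delta}, it multiplies $z$ and $\tilde\pi$ by the class of a sequence of series of order $\delta_n$, and this class is non-zero in both fields. Hence $z$ is transcendental over $k$ in $\kappa_O$, and the extensions $\kappa_O/k(z)$ and $F^{\gr}/k(\tilde\pi)$ are separable.

Finally, $L\otimes_KK_n$ is a field. Indeed, $L\otimes_KK'_n$ is a field whose residue field is purely inseparable over $k$, and so linearly disjoint from $k_n$.

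\medskip
It follows that $V({}^*K')=\cV(O')$ and $V({}^*K'')=\cV(O'')$. Both sets surject onto $\cV(\overline O)$, by smoothness. This proves the assertion on $V$ for almost all $n$.

Let $\cN$ be the N\'eron $lft$-model of $E_\cK$. Taking $c=0$, we get $E({}^*K)=\cN(O)$. We call a point of this group \emph{neutral} if its $n$-th term specializes to the identity component of the N\'eron model of $E_{K_n}$ for almost all $n$. By (N1), this notion is insensitive to extensions of index one.

\medskip
\textit{Claim 2: every point $x$ in the kernel of $\cN(O)\to\cN(O/s^r)$ is neutral.}
Choose an affine neighbourhood $U$ of the zero section of $\cN$, and an \'etale map $\xi$ from $U$ to affine space with $\xi(0)=0$. Let $B$ be the ultraproduct of the rings $R_n\langle y\rangle$, and put $\Omega=B[1/s^{\delta+1}]$. The pair $(B,sB)$ is henselian, and $s^r\Omega$ is an ideal of $B$ contained in $sB$. Being henselian depends only on the ideal as a non-unital ring, so $(\Omega,s^r\Omega)$ is henselian.

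Hence $y\,\xi(x)$ lifts uniquely to a point of $U(\Omega)$ that is zero modulo $s^r$. By uniqueness, its values at $y=0$ and $y=1$ are $0$ and $x$. For almost all $n$, we obtain a morphism from the closed unit disc over $K_n$ to $E^{an}_{K_n}$ that joins $0$ and $x_n$. The claim now follows from (N2).

\medskip
\textit{Claim 3: if $g'\in\cN(O')$ is neutral and $g''\in\cN(O'')$ has the same image in $\cN(\overline O)$, then $g''$ is neutral.}
Let $R'_{1,n}$ be the completed local ring of the N\'eron model of $E_{K'_n}$ at the generic point of the identity component of its special fiber. Let $x'_n$ be the tautological point over this ring. Translation by $g'_n$ induces an $R'_n$-automorphism $\gamma'_n$ with $\gamma'_nx'_n-x'_n=g'_n$.

Smooth affine schemes lift locally, so there is a complete extension $R''_{1,n}$ of index one of $R''_n$ with $R''_{1,n}/s^{r_n}\cong R'_{1,n}/s^{r_n}$ over $k[s]/s^{r_n}$. By formal smoothness, $\gamma'_n\bmod s^{r_n}$ lifts to an $R''_n$-automorphism $\gamma''_n$ of $R''_{1,n}$.

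Form $O'_1$, $O''_1$ and $\overline O_1$ from these rings. By Claim 1, $x'\in\cN(O'_1)$. Choose $x''\in\cN(O''_1)$ with the same image in $\cN(\overline O_1)$. Then $\gamma''x''-x''$ and $g''$ have the same image in $\cN(\overline O_1)$. The first of these points is neutral, because the components of the N\'eron model are defined over $k$, by (N1). By Claim 2, so is $g''$.

\medskip
Claims 2 and 3, and the symmetric statements, show that ${}^*\Phi(E_{K'})$ and ${}^*\Phi(E_{K''})$ are quotients of $\cN(\overline O)$ by the same subgroup. It remains to see that the resulting isomorphism is internal, that is, an ultraproduct of isomorphisms.

Cover $\cN$ by countably many affine charts. Two points have the same image in $\cN(\overline O)$ iff, for some chart and some integer $m$, their coordinates multiplied by $s^{m(\delta+1)}$ are integral and agree modulo $s^r$. So the graph of the isomorphism is a countable union of internal sets. Their projections cover ${}^*\Phi(E_{K'})$, and by $\aleph_1$-saturation finitely many of them suffice. The graph is therefore internal. Thus $\Phi(E_{K'_n})\cong\Phi(E_{K''_n})$ for almost all $n$, a contradiction.
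\end{proof}

\begin{theorem}\label{thm-main}
Let $A$ be an abelian $K$-variety. There are positive integers $N$ and $C$ with the following property. Let $K'$ and $K''$ be totally ramified extensions of degrees $d'$ and $d''$ that are $(N,r)$-congruent for some $r\geq C(\delta(K')+1)$. Then $A_{K'}$ and $A_{K''}$ have the same toric rank $t$, and
$$\frac{\phi(A_{K'})}{(d')^t}=\frac{\phi(A_{K''})}{(d'')^t}.$$
Moreover, $t$ is the toric rank of $A$ over the maximal tame subextension of $K'$.
\end{theorem}
\begin{proof}
Take $L$ as in Section \ref{subsec-unif}, and $e'$ as in Lemma \ref{lem-disjoint}. For each divisor $m$ of $e'$, form the group $E$ attached to $A_{K(m)}$. Let $e_m$ be the integer that Section \ref{sec-ext} associates with it, for the uniformizer $\pi^{1/m}$. Let $N$ be a common multiple of the numbers $me_m$. It is divisible by $pe'$.

For $C$ large, we have $\delta(K')=\delta(K'')$, and Lemma \ref{lem-disjoint} shows that both fields meet $L$ in $K(m)$, where $m=\gcd(d',e')$. So they are linearly disjoint from $L$ over $K(m)$. Choose $m$-th roots of their types with $(u')^{1/m}\equiv\mu^{N/m}(u'')^{1/m}\bmod s^r$. These roots define embeddings of $K(m)$ for which $K'$ and $K''$ are $(e_m,\lfloor r/m\rfloor)$-congruent over $K(m)$. The invariant $\delta$ is unchanged.

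For $C$ large, Proposition \ref{prop-compare} applies over $K(m)$ to $E$ and to the finitely many torsors $V_\eta$. All the assertions now follow from Lemma \ref{lem-unif} over $K(m)$.
\end{proof}

\section{Rationality of the component series}\label{sec-rat}
We put $\mathscr Z=\Z[T,(T^j-1)^{-1}]_{j>0}$.

\subsection{The series in all degrees}
\begin{theorem}\label{thm-rat}
Let $A$ be any abelian $K$-variety. For each $d\geq1$, let $K_d/K$ be totally ramified of degree $d$. Assume one of the following:
\begin{enumerate}
\item all the $K_d$ have the same type $u\in k[[s]]^\times$, and $du/ds\neq0$;
\item $k$ is algebraically closed, and each $K_d$ has minimal different among the extensions of degree $d$.
\end{enumerate}
Then $\phi(A_{K_d})=c_d\,d^{\,t_d}$ for large $d$, with periodic sequences $c_d\in\Q_{>0}$ and $t_d\in\Z_{\geq0}$. These depend only on $A$, $\pi$ and $u$ in case (1), and only on $A$ in case (2). The series
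$$\sum_{d\geq1}\phi(A_{K_d})T^d$$
belongs to $\mathscr Z$ and has a pole of order $t_{tame}(A)+1$ at $T=1$.
\end{theorem}
\begin{proof}
In case (1), formula \eqref{eq-delta} bounds $\delta(K_d)$ for large $d$. So Theorem \ref{thm-main} applies to any two extensions of type $u$ whose degrees are large and congruent modulo $N$.

In case (2), every element of $k^\times$ is an $N$-th power. The same argument therefore applies once we know that each $K_d$ has type $\mu(1+s)$ for some $\mu\in k^\times$. This is clear if $p\nmid d$. If $p\mid d$, minimality means that $\delta(K_d)=1$. After scaling $s$, the field then has a type $u=\mu(1+s+\cdots)$. We solve $w^d(1+sw)=u/\mu$ with $w=1+s\omega$ and $\omega\in k[[s]]$. After subtracting $1+s$ and dividing by $s^2$, this equation reduces modulo $s$ to $\omega+\epsilon\omega^p=\beta$ for some $\epsilon,\beta\in k$. So it has a solution, by Hensel's lemma. A lift of $sw$ is a uniformizer that gives the type $\mu(1+s)$.

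This proves the first assertion, and the last part of Theorem \ref{thm-main} gives $\max t_d=t_{tame}(A)$. Multiplying the series by $(1-T^N)^{t_{tame}(A)+1}$ thus gives an element of $\Z[T]$. Since the $c_d$ are positive, the series grows like a positive multiple of $(1-T)^{-t_{tame}(A)-1}$ as $T\to1^-$.
\end{proof}

\subsection{The tame series}
\begin{cor}\label{cor-tame}
For every abelian $K$-variety $A$, the series $S_\phi(A;T)$ belongs to $\mathscr Z$, has negative degree, and has a pole of order $t_{tame}(A)+1$ at $T=1$.
\end{cor}
\begin{proof}
We show that the formula $\phi(A_{K(d)})=c_dd^{\,t_d}$ holds for \emph{every} $d$ prime to $p$. The coefficients of $S_\phi(A;T)$ are then given by a quasi-polynomial for all $d\geq0$, vanishing on multiples of $p$. This implies that the degree is negative, and the other assertions follow as above.

Fix $d$, and form $E$ and the $V_\eta$ for $A_{K(d)}$. Let $\ell\equiv1\bmod N$ be a large prime. Then $t(A_{K(d)})=t_d$ and $\phi(A_{K(d\ell)})=c_d(d\ell)^{t_d}$. By Lemma \ref{lem-unif}, $\phi(E_{K(d\ell)})$ is bounded as $\ell$ varies. So for large $\ell$, the Galois group of $K(d\ell)/K(d)$ acts trivially on $\Phi(E_{K(d\ell)})$.

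Base change and the trace induce maps between $\Phi(E_{K(d)})$ and $\Phi(E_{K(d\ell)})$, as in \cite[5.3]{HN}. Both compositions are now multiplication by $\ell$, so these groups are isomorphic for large $\ell$. Also, the order of $V_\eta$ is prime to $\ell$, so it has a point over $K(d\ell)$ iff it has one over $K(d)$. Lemma \ref{lem-unif} gives $\phi(A_{K(d\ell)})=\ell^{t_d}\phi(A_{K(d)})$, as required.
\end{proof}

\subsection{An irrational series}
\begin{prop}\label{prop-example}
Assume that $k$ is algebraically closed. Let $J$ be the Jacobian of the smooth projective curve with affine equation
$$x^{p+1}=y^p-\pi y-\pi.$$
For each $d$, let $K_d$ be an extension of degree $d$ and type $1$, for instance $K(\pi^{1/d})$. If $d=p^nm$ with $p\nmid m$, then
$$\phi(J_{K_d})=\begin{cases}p^{\gcd(m,p+1)-1}&\text{if $n$ is even,}\\ p^{p}&\text{if $n$ is odd.}\end{cases}$$
The series $\sum_{d\geq1}\phi(J_{K_d})T^d$ is not rational.
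\end{prop}
\begin{proof}
Put $a_0=1$ and $a_l=s^{d/p+\cdots+d/p^l}$ for $1\leq l\leq n$, and let $a=a_1+\cdots+a_n$. Modulo $\pi^2$, we have $a_l^p\equiv\pi a_{l-1}$ and $a^p\equiv a_1^p+\cdots+a_n^p$. Hence
$$a^p-\pi a-\pi\equiv-\pi a_n\bmod\pi^2.$$
This element has valuation $1+p^{-1}+\cdots+p^{-n}<2$. Its order in $s$ is $b=m(1+p+\cdots+p^n)$, which is prime to $p$.

Substitute $y+a$ for $y$. The coefficients of $y,\ldots,y^{p-1}$ are divisible by $\pi$, so they lie strictly above the Newton segment joining $y^p$ to the constant term. The lower Newton polytope of the curve thus has a single face, a triangle whose vertices correspond to $1$, $x^{p+1}$ and $y^p$. Put $r=\gcd(p+1,b)$. The reduction along the face is isomorphic to $X^r=Y+1$, and the reductions along the edges are separable. So the equation is $\Delta_v$-regular in the sense of \cite{Dok}.

By \cite[Thm.~1.1]{Dok}, the curve has a regular model with strict normal crossings whose dual graph is a star. Its centre has multiplicity $D=p(p+1)/r$. There are $r$ chains ending in multiplicity $(p+1)/r$, one ending in multiplicity $1$, and one ending in multiplicity $p$. The last chain is empty if $D=p$. When the graph is a tree and the multiplicities are coprime, the order of the component group is the product of the multiplicities, each raised to its valency minus two \cite[9.6.6]{BLR}. This gives
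$$\phi(J_{K_d})=D^{-2}\cdot p^r\cdot D\cdot(D/p)=p^{r-1}.$$
Modulo $p+1$, we have $b\equiv m$ for even $n$, and $b\equiv0$ for odd $n$. The formula follows.

A rational series with bounded integer coefficients has eventually periodic coefficients. Let $N$ be a period, which we may take divisible by $p+1$. Choose $m$ prime to $p$ with $pm\equiv1$ modulo the prime-to-$p$ part of $N$. For large even $n$, the degrees $p^n$ and $p^{n+1}m$ are congruent modulo $N$, but the coefficients are $1$ and $p^p$. This is a contradiction.
\end{proof}

\noindent\textbf{Remarks.}
(1) For $p\mid d$, the separable extension defined by $\pi=s^d(1+s^{d+1})$ has type $1$ and $\delta\leq d+1$. For any $N$, the last paragraph of the proof gives pairs of such fields that are $(N,p^n)$-congruent, have $\delta=O(p^n)$, and violate the conclusion of Theorem \ref{thm-main}. So the bound $C(\delta+1)$ in that theorem cannot be replaced by a function that is $o(\delta)$.

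(2) Theorem \ref{thm-rat} makes no assertion about non-constant types $u\in k[[s^p]]$.

\end{document}
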